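# Grothendieck–Riemann–Roch theorems for arbitrary Artin stacks

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

A coherent sheaf on an algebraic stack records representations of the stabilizer groups, and rational Chow groups forget most of this information. The classifying stack of a finite group already shows that a Riemann–Roch formula must take its values somewhere else. Extending Kawasaki's formula for orbifolds, Toën [T1, T2] showed that the homology of the inertia stack is a suitable target. He called it homology with coefficients in the representations.

The main theorem of [T2, §3.2.3] concerns separated Deligne–Mumford stacks. In higher $G$-theory it requires quasi-projective moduli spaces, and either a representable morphism or a smooth source. For Artin stacks, the Grothendieck–Riemann–Roch formulas of [T2] assume smoothness, together with strong projectivity of the morphism or equidimensionality of the stabilizers. The general case of a proper morphism between smooth stacks with affine diagonal is left open in [T2, §3.4], even for $G_0$. Many moduli stacks fall outside these hypotheses: they are singular, their stabilizers jump in dimension, and they need not be global quotients.

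We remove these hypotheses. Let $I_\mu X$ be the cyclotomic inertia stack of $X$, which classifies the objects of $X$ together with a faithful action of some $\mu_n$. Let $H_*^{rep}(X)$ be its motivic Borel–Moore homology. Coefficients are taken in $\mathbf Q(\mu_\infty)$. We call a proper morphism *tame* if its relative stabilizers are finite and linearly reductive.

**Theorem.** *Let $k$ be any field. For every algebraic stack $X$ of finite type over $k$, with separated diagonal, there are maps in all degrees*
$$\tau^{rep}_X:\mathbf G_i(X)\longrightarrow H_i^{rep}(X)$$
*with the following properties.*

1. *They commute with direct images by all tame proper morphisms, representable or not.*
2. *They are linear for the Chern character, commute with localization sequences, and commute with smooth inverse images up to a Todd class.*
3. *They are bijective if the stabilizers are affine and contain no nontrivial torus. For arbitrary $X$, they identify $H^{rep}_*(X)$ with a completion of $\mathbf G_*(X)$.*

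In characteristic zero, every proper morphism of stacks with affine diagonal is tame. In characteristic $p$, this holds for those of finite cohomological dimension. The theorem therefore settles Toën's problem, and extends the answer to singular stacks, arbitrary stabilizers and higher $G$-theory. Its Lefschetz form, Theorem 3.1, holds in mixed characteristic too. We also show that neither the tameness in (1) nor the completion in (3) can be dropped. In particular, $\tau^{rep}$ can have a kernel on a stack with affine diagonal.

The proof uses no Chow lemma. We specialize a class on $X$ to the normal cone of $I_\mu X\to X$. One would then like to invert the direct image along the vertex of this cone. But the cone is a stack, and its vertex is not proper. The main step is to define this direct image by a second canonical degeneration. Both degenerations can be pulled back along any morphism to $X$, and this gives covariance.

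The closest earlier work is the following.

* For quotient stacks over $\mathbf C$, Edidin and Graham [EG1, EG2] proved nonabelian localization and completion theorems. Krishna and Sreedhar [KS] obtained a covariant Riemann–Roch isomorphism for separated quotient stacks, with quasi-projective moduli spaces in higher degrees, and asked for an extension to Artin stacks.
* Choudhury, Deshmukh and Hogadi [CDH] treat smooth separated Deligne–Mumford stacks. For tame quotient stacks, the cyclotomic inertia of [AGV] is used in the work of Schadeck, Sala and Vistoli; see [Sc, Sa].
* Khan [Kh2] constructs a Riemann–Roch map for Artin stacks with values in the homology of $X$ itself; see also Jin [J] for schemes. That map does not see the twisted sectors and cannot be covariant for non-representable morphisms. The results of our appendix are essentially theirs. We give proofs to obtain the precise compatibilities we need.
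* Normal cones of fixed loci were used for singular schemes by Baum, Fulton and Quart [BFQ, Q], and in virtual localization in [AKLPR].

Chapter 1 constructs the two degenerations. Chapter 2 defines the localization operator and proves its transitivity. Chapter 3 contains the Riemann–Roch theorems and the counterexamples. The appendix, which compares $G$-cohomology with motivic homology, uses no result of Chapters 2 and 3.

### Notations and conventions

The base $S$ is a separated noetherian scheme of finite dimension. In §§3.2, 3.3 and 4.2 it is the spectrum of a field $k$. A *stack* is an algebraic stack of finite type over $S$ with quasi-compact separated diagonal, as in [T2]. Representable means representable by algebraic spaces. Subscripts denote base change.

Put $\Lambda=\mathbf Q(\mu_\infty)\subset\mathbf C$ and $\mathbf e(a)=\exp(2\pi ia)$. We write $\mathbf G(X)$ and $\mathbf K(X)$ for the $K$-theory spectra of bounded coherent complexes and of perfect complexes, **tensored with $\Lambda$**. The $G$-cohomology of $X$ is
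$$\underline{\mathbf G}(X)=\lim_{U\to X}\mathbf G(U),$$
where $U$ runs over the affine schemes smooth over $X$. Limits and colimits are homotopical. On a disjoint union of stacks, we take the product of the values on the pieces.

We use the following standard facts ([T2, §§2.1, 2.2.1], [Kh1], and [AOV] for tameness).

* $\mathbf G$ is a $\mathbf K$-module. It has inverse images for morphisms of finite Tor-dimension and direct images for tame proper morphisms. The projection formula and Tor-independent base change hold, functorially at the level of spectra.
* $\mathbf G$ satisfies localization, the projective bundle formula, and homotopy invariance for torsors under vector bundles.
* If $Z$ is a stack over an algebraic space $B$, then $U\mapsto\mathbf G(Z_U)$ is a sheaf on the smooth site of $B$.

## 1. Chapter 1: Generalities on fixed stacks

The cyclotomic inertia is a fixed stack for a trivial action. Nontrivial actions appear as soon as one forms fibre products over it, so we allow them from the start.

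### 1.1 Fixed stacks and sectors

Let $D=\mu_n$. We identify its characters, or *weights*, with $\frac1n\mathbf Z/\mathbf Z$. A graded module or complex is *moving* if its part of weight $0$ vanishes. A cone is moving if its module of linear functions is.

A $D$-stack is a stack $X$ with an action of $D$. Its fixed stack $X^D$ classifies the equivariant morphisms $U\to X$ from schemes with trivial action. The functor $X\mapsto X^D$ commutes with fibre products. A *base* is a stack with trivial action. If $X$ is a $D$-stack over a base $B$, we put
$$X^{D/B}=X^D\times_{B^D}B .$$
When $X\to B$ is representable and separated, this is the usual closed fixed locus.

**Lemma 1.1.**

1. *The morphism $X^D\to X$ is representable, separated and of finite type.*
2. *If $n\mid n'$, then $X^{\mu_n}\to X^{\mu_{n'}}$ is an open and closed immersion. In particular, so is $B\to B^D$ for a base $B$.*
3. *If $g:X\to Y$ is smooth and equivariant, then $g^D$ is smooth. Its cotangent complex is the weight $0$ part of $L_g|_{X^D}$.*
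4. *If $X\to B$ is tame and proper, then $X^{D/B}\to X$ is finite.*

**Proof:** (1) The fibre over $x\in X(U)$ is the functor of homomorphic sections of $\mathrm{Aut}_{[X/D]}(x)\to D_U$. It is closed in a Weil restriction along the finite flat morphism $D_U\to U$. Such restrictions preserve separated algebraic spaces of finite type [R, §3].

(2) We impose that the section be trivial on $\ker(\mu_{n'}\to\mu_n)$, which is a closed condition. It is also formally étale. Indeed, a homomorphism from a diagonalizable group which is trivial modulo a square-zero ideal takes its values in an additive group, so it is trivial.

(3) Equivariant liftings along a square-zero extension of an affine scheme $U$ by a module $J$ of weight $0$ are governed by $\mathrm{Ext}^*_{U\times BD}(L_g,J)$. These groups only see the weight $0$ part of $L_g$, which is perfect of amplitude $[0,1]$.

(4) We may take $B$ affine. Then $[X/D]$ is a tame stack. By [AOV, §2 and Theorem 3.2], fppf locally on its moduli space it is a quotient by $H=\Delta\rtimes Q$. Here $\Delta$ is a diagonalizable $p$-group and $Q$ is constant of order prime to $p$, where $p$ is the characteristic exponent at the point considered. Write $D=\mu_{p^a}\times\mu_m$ with $m$ locally invertible. The functor in (1) is closed in
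$$\mathrm{Hom}(\mu_{p^a},\Delta)\times\mathrm{Hom}(\mu_m,H).$$
The first factor is finite étale, and the second is étale locally closed in $H$. $\Box$

We put $X^\mu=\bigcup_{n\mid n'}X^{\mu_{n'}}$. For the trivial action, $X^\mu$ is $I_\mu X$. This description makes $I_\mu X$ functorial for all morphisms.

**Definition 1.2.** A *sector* of $X$ over $B$ is an open substack $T\subset X^{D/B}$, with the trivial action and the tautological equivariant morphism $\pi:T\to X$.

**Lemma 1.3.** *For a sector $\pi$, the sheaves $H^0(L_\pi)$ and $H^{-1}(L_\pi)$ are moving.*

**Proof:** Let $U\to T$ be smooth with $U$ affine, and let $J$ be a module of weight $0$ on $U$. An equivariant square-zero extension of $U$ by $J$ has trivial action. An equivariant extension of $U\to X$ to it is therefore the same as an extension of $U\to T$. By deformation theory [O, Theorem 1.1], the map of equivariant groups
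$$\mathrm{Ext}^j(L_{U/T},J)\longrightarrow\mathrm{Ext}^j(L_{U/X},J)$$
is bijective for $j=0,1$. The source vanishes for $j>0$. Hence $\mathrm{Ext}^j(L_\pi|_U,J)=0$ for $j=0,1$ and every $J$. $\Box$

### 1.2 Two degenerations

A *degeneration* of a $D$-stack $Z$ is a $D$-stack $\mathcal Z\to\mathbf A^1$ with an identification $\mathcal Z|_{\mathbf G_m}=Z\times\mathbf G_m$. The action on $\mathbf A^1$ is trivial, and $t$ is its coordinate.

A separated representable morphism $\pi:T\to X$ has a deformation to the normal cone $M_\pi\to X\times\mathbf A^1$; see [Kr, §5.1] and [M, §2]. It is constructed by smooth descent from the case of a closed immersion, and the construction works over any base. We recall its properties.

* It is a degeneration of $X$ without $t$-torsion. Its special fibre is the normal cone $\mathfrak C$, a closed subcone of $\mathfrak N=h^1/h^0(L_\pi^\vee)$. The two are equal if $\pi$ is a local complete intersection.
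* There is a morphism $T\times\mathbf A^1\to M_\pi$ which is $\pi$ over $\mathbf G_m$ and the vertex over $0$.
* If $\pi'$ is the base change of $\pi$ along $X'\to X$, then $M_{\pi'}\to M_\pi\times_XX'$ is a closed immersion. It is an isomorphism if $X'\to X$ is flat.

For a sector we apply this to $T\times BD\to[X/D]$, so that everything is equivariant. By Lemma 1.3, over any affine scheme smooth over $T$ there is a *presentation*
$$\mathfrak C=[C/E],\qquad d:E\to C,$$
with $C$ a moving cone and $E$ a moving vector bundle. We do not assume that one exists globally.

The second degeneration is
$$W_\pi=(\mathbf A^1\times\mathfrak C)\times_{\mathfrak C}T,$$
where the maps to $\mathfrak C$ are scalar multiplication and the vertex. Its objects are triples $(t,\ c,\ tc\simeq0)$. It is a degeneration of $T$. Its special fibre is $\mathfrak C\times_TA$, where
$$A=T\times_{\mathfrak C}T=\operatorname{Spec}\operatorname{Sym}H^0(L_\pi)$$
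is a moving cone, affine over $T$.

**Lemma 1.4.** *The vertex morphisms $T\times\mathbf A^1\to M_\pi$ and $T\times\mathbf A^1\to W_\pi$ are sectors.*

**Proof:** By Lemma 1.3, the groupoid of equivariant sections of $\mathfrak N$ over any affine $T$-scheme with trivial action is trivial. So $\mathfrak C^{D/T}=T$, and therefore $W_\pi^{D/T}=T\times\mathbf A^1$.

The morphism $T\times\mathbf A^1\to M_\pi^D$ is thus an open immersion over $0$ as well as over $\mathbf G_m$. It is a monomorphism, since this can be checked on fibres. It is flat by the local criterion, since its source has no $t$-torsion. Hence it is an open immersion. $\Box$

## 2. Chapter 2: $G$-theory and localization

We attach to each sector $T\to X$ an operator defined on all $D$-stacks over $X$, in the manner of a refined Gysin map. The transitivity of these operators, Theorem 2.7, will reduce each formula to the case where the target has trivial action.

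### 2.1 First properties

**Definition 2.1.** For a $D$-stack $Z$ over a base $B$, put
$$\mathbf G^D(Z)=\mathbf G([Z/D])\otimes_{\Lambda[\frac1n\mathbf Z/\mathbf Z],\,\mathbf e}\Lambda,\qquad \mathbf G(Z/B)=\lim_{U\to B}\mathbf G^D(Z_U).$$

The spectrum $\mathbf G^D(Z)$ is a direct factor of $\mathbf G([Z/D])$. It does not change when $n$ is replaced by a multiple $n'$, as one sees by decomposing sheaves under $\ker(\mu_{n'}\to\mu_n)$.

The operations and formulas of $G$-theory pass to $\mathbf G(-/B)$. For $Z\to B'\to B$ there is a map
$$can:\mathbf G(Z/B)\to\mathbf G(Z/B').$$
By descent it is an equivalence when $B'\to B$ is representable. We have $\mathbf G(Z/S)=\mathbf G^D(Z)$ and $\mathbf G(B/B)=\underline{\mathbf G}(B)$.

A class on $B\times BD$ with weight components $y_a$ acts on $\mathbf G(Z/B)$ as $\sum\mathbf e(a)y_a$. If $E$ is a moving vector bundle on $B$, then $\lambda_{-1}(E^\vee)$ acts invertibly, because it is locally a nonzero scalar.

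**Lemma 2.2.** *Direct image induces an equivalence $\mathbf G(Z'/B)\simeq\mathbf G(Z/B)$ in each of the following cases.*

1. *$Z\to B$ is representable and separated, and $Z'=Z^{D/B}$.*
2. *$Z=Z'\times_BC$ for a moving cone $C$ over $B$, and $Z'$ is embedded by the vertex.*

**Proof:** We may take $B$ affine. Case (1) is then Thomason's concentration theorem [Th, §2]. In case (2), stratify $Z\setminus Z'$ so that on each stratum some function of nonzero weight $a$ is invertible. On that stratum the character $a$ is trivialized, so the nonzero scalar $1-\mathbf e(a)$ kills $\mathbf G^D$. Conclude by localization. $\Box$

A degeneration $\mathcal Z$ of $Z$ over $B$ gives a specialization map
$$sp:\mathbf G(Z/B)\to\mathbf G(\mathcal Z_0/B),\qquad x\mapsto\partial(\{t\}\cdot pr^*x).$$
Here $\{t\}\in\mathbf K_1(\mathbf G_m)$, and the sign of the boundary $\partial$ is chosen so that $sp$ is the identity for $Z\times\mathbf A^1$. Specialization commutes with flat inverse images and tame proper direct images.

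### 2.2 Covariant descent

The following result is proved in §4.1. For Deligne–Mumford stacks, compare [T2, §2.2.2].

**Proposition 2.3.** *Let $F$ be proper with finite diagonal over an affine scheme. The composite*
$$\operatorname*{colim}_{Z\to F}\mathbf G(Z)\longrightarrow\mathbf G(F)\longrightarrow\underline{\mathbf G}(F)$$
*is an equivalence, where $Z$ runs over the algebraic spaces proper over $F$.*

Let $h:F\to B$ be proper with finite diagonal, with trivial actions. Applying the proposition to each $F_U$ and passing to the limit gives a section
$$\iota:\underline{\mathbf G}(F)\to\mathbf G(F/B)$$
of $can$. The direct images $\mathbf G(Z)\to\mathbf G(U)$ define $h_*:\underline{\mathbf G}(F)\to\underline{\mathbf G}(B)$. For tame $h$, this is $\iota$ followed by the direct image of coherent complexes.

### 2.3 The localization operator

Let $\pi:T\to X$ be a sector, and let $Z$ be a $D$-stack over $T$. Specialization in $Z\times_TW_\pi$ and Lemma 2.2(2) define a map
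$$\rho:\mathbf G(Z/T)\xrightarrow{\ sp\ }\mathbf G(Z\times_T\mathfrak C\times_TA/T)\xleftarrow{\ \sim\ }\mathbf G(Z\times_T\mathfrak C/T).$$
It replaces the direct image along the vertex.

**Proposition 2.4.** *The map $\rho$ is an equivalence. Given a presentation $q:C\to[C/E]=\mathfrak C$, one has*
$$\lambda_{-1}(E^\vee)\cdot q^*\rho(z)=(0_C)_*z. \tag{2.1}$$

**Proof:** We first prove (2.1), omitting the factor $Z\times_T-$ from the notation. The inverse image of $W_\pi$ by $q$ is the closed substack
$$\{(t,c,v):tc=d(v)\}\subset\mathbf A^1\times C\times_TE.$$
Over $\mathbf G_m$ it is the image of $\gamma(t,v)=(t,t^{-1}d(v),v)$. Pushing forward to $C\times_TE$, we get
$$(0_E)_*q^*\rho(z)=\partial(\{t\}\cdot\gamma_*pr^*z).$$

By Tor-independent base change, the restriction of $\gamma_*pr^*z$ to $v=0$ is the inverse image of $(0_C)_*z$ on $\mathbf G_m\times C$. Restriction to $v=0$ is an equivalence by homotopy invariance. So $\gamma_*pr^*z$ is itself the inverse image of $(0_C)_*z$. It follows that
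$$(0_E)_*q^*\rho(z)=pr^*(0_C)_*z$$
on $C\times_TE$. Restricting to $v=0$ and using the Koszul complex gives (2.1).

In (2.1), the maps $q^*$, $\lambda_{-1}(E^\vee)$ and $(0_C)_*$ are invertible. Thus $\rho$ is an equivalence over each affine scheme smooth over $T$, and hence in the limit. $\Box$

**Definition 2.5.** Let $\pi:T\to X$ be a sector over $B$. For a $D$-stack $Z$ over $X$, the *localization operator* is
$$\pi^!:\mathbf G(Z/B)\xrightarrow{sp}\mathbf G(Z_T\times_T\mathfrak C/B)\xrightarrow{can}\mathbf G(Z_T\times_T\mathfrak C/T)\xrightarrow{\rho^{-1}}\mathbf G(Z_T/T),$$
where the specialization is taken in $Z\times_XM_\pi$. For $Z=X$ we write it as
$$\psi_{T/X}:\mathbf G(X/B)\to\underline{\mathbf G}(T).$$

**Lemma 2.6.**

1. *The operator $\pi^!$ is linear over $\mathbf K([Z/D])$. It commutes with tame proper direct images and flat inverse images in $Z$, with inverse images between smooth $Z$-stacks, and with localization sequences. These compatibilities are functorial at the level of spectra.*
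2. *It is compatible with the maps $can$, with replacing $n$ by a multiple, and with restriction to an open substack of $T$.*
3. *Let $X'\to X$ be an invariant immersion, or the base change of a flat representable morphism $B'\to B$. The operator of the sector $T'=T\times_XX'\to X'$ agrees with $\pi^!$ on stacks over $X'$.*
4. *If $\pi$ is the identity, then $\pi^!=can$.*

**Proof:** Each map used in the definition has the properties (1) and (2). In (4), both degenerations are constant. In the flat case of (3), both degenerations commute with the base change.

For a closed immersion, $M_{\pi'}$ and $W_{\pi'}$ are closed in the base changes of $M_\pi$ and $W_\pi$, and agree with them over $\mathbf G_m$. If $j:\mathfrak C'\to\mathfrak C_{T'}$ is the inclusion, this gives $j_*sp'=sp$ and $j_*\rho'=\rho$. Assertion (3) follows. $\Box$

**Theorem 2.7 (Transitivity).** *Let $X\to Y$ be any equivariant morphism over $B$. Let $\pi:I\to Y$ and $T\to X$ be sectors such that $X^D\to Y^D$ maps $T$ into $I$. Then $T$ is a sector of $X_I=X\times_YI$ over $I$, and*
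$$\psi_{T/X}=\psi_{T/X_I}\circ\pi^! .$$

**Proof:** The first assertion follows from $X_I^{D/I}=X^D\times_{Y^D}I$.

Let $\mathcal Z$ be a degeneration of a $D$-stack $Z$, and suppose that a sector $T\to Z$ extends to a sector $T\times\mathbf A^1\to\mathcal Z$ over $\mathbf A^1$. By Lemma 2.6(1) and (3), $\psi$ commutes with $pr^*$, with $\{t\}$ and with $\partial$. The degeneration $T\times\mathbf A^1$ is constant, so
$$\psi_{T/\mathcal Z_0}\circ sp=\psi_{T/Z}. \tag{2.2}$$

Fixed stacks commute with fibre products. By Lemma 1.4, formula (2.2) therefore applies to the degeneration $X\times_YM_\pi$ of $X$ and to the degeneration $X_I\times_IW_\pi$ of $X_I$. Put $P=X_I\times_I\mathfrak C$. The first degeneration gives
$$\psi_{T/X}=\psi_{T/P}\circ can\circ sp .$$
The second, together with Lemma 2.6(3) for the closed immersion $P\to P\times_IA$, gives
$$\psi_{T/X_I}=\psi_{T/P}\circ\rho .$$
Since $\rho\circ\pi^!=can\circ sp$, the theorem follows. $\Box$

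## 3. Chapter 3: Riemann–Roch theorems

We first prove a formula with values in the $G$-cohomology of $I_\mu X$. Over a field we then compose it with the isomorphism of the appendix.

### 3.1 The Lefschetz–Riemann–Roch formula

Give a stack $X$ the trivial action. By Lemma 2.6(2), the maps $\psi_{X^{\mu_n}/X}$ assemble into
$$\psi_X:\mathbf G_*(X)\longrightarrow\underline{\mathbf G}_*(I_\mu X).$$
A class $y\in\mathbf K_*(X)$ has weight components $y_a$ on $I_\mu X$, indexed by $a\in\mathbf Q/\mathbf Z$. We put $\phi(y)=\sum\mathbf e(a)y_a$.

We also define
$$\widehat{\mathbf G}(X)=\lim_{H\to X}\mathbf G(H),$$
where $H\to X$ runs over the smooth separated representable morphisms whose source has finite stabilizers. This is an algebraic form of completion with respect to the family of finite subgroups, in the sense of [AHJM].

**Theorem 3.1 (Lefschetz–Riemann–Roch).** *The following hold for all stacks over $S$.*

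1. *If $f:X\to Y$ is tame and proper, so is $I_\mu f$, and $\psi_Yf_*=(I_\mu f)_*\psi_X$.*
2. *One has $\psi_X(yx)=\phi(y)\psi_X(x)$, and $\psi$ commutes with localization sequences. On $X\subset I_\mu X$ it is the canonical map.*
3. *Let $g:X\to Y$ be smooth. Suppose that, after a smooth base change $P\to I_\mu X$, the moving part of $L_g$ is a complex of moving vector bundles $[N^\vee\to E^\vee]$ in degrees $0,1$. Then on $P$*
$$\psi_X(g^*y)=\lambda_{-1}(E^\vee)\,\lambda_{-1}(N^\vee)^{-1}\cdot(I_\mu g)^*\psi_Y(y).$$
4. *If the geometric stabilizers of $X$ are affine and contain no nontrivial torus, then $\psi_X$ is bijective.*
5. *For every $X$, the map $\psi_X$ factors through an isomorphism $\widehat{\mathbf G}_*(X)\simeq\underline{\mathbf G}_*(I_\mu X)$.*

**Proof:** Assertion (2) is contained in Lemma 2.6. We prove three lemmas for arbitrary actions. The first contains (3), and the third contains (4).

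**Lemma 3.2.** *The formula in (3) holds for every smooth equivariant $g:X\to Y$ and every induced morphism of sectors $h:T\to I$.*

**Proof:** By Theorem 2.7 and Lemma 2.6(1), we may replace $g$ by $X_I\to I$, and so assume $Y=I$. Lemma 1.1(3) shows that $T\to X$ is a local complete intersection whose conormal complex is the moving part of $L_g$. Its normal cone $\mathfrak C$ is thus a vector bundle stack.

The deformation $M_{T\to X}$ is smooth over $I\times\mathbf A^1$, by the local criterion of flatness. Hence $sp(g^*y)$ is the inverse image of $y$ on $\mathfrak C$. Over $P$ we have $\mathfrak C=[N/E]$ and $(0_N)_*z=\lambda_{-1}(N^\vee)pr^*z$. By (2.1), $\rho$ is the inverse image map multiplied by $\lambda_{-1}(N^\vee)\lambda_{-1}(E^\vee)^{-1}$. $\Box$

**Lemma 3.3.** *Let $f:X\to Y$ be equivariant, proper and representable over a base $B$. Let $\pi:I\to Y$ be a sector over $B$, and let $h:T\to I$ be its inverse image by $f^D$. Then $\psi_{I/Y}f_*=h_*\psi_{T/X}$ on $\mathbf G_*(X/B)$.*

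**Proof:** The morphism $j:T\to X_I$ is the inclusion of the fixed locus over $I$. By Lemma 2.2(1), we can write $\pi^!x=j_*w$. Theorem 2.7 and Lemma 2.6(3),(4) give
$$\psi_{T/X}(x)=\psi_{T/X_I}(j_*w)=w. \tag{3.1}$$
On the other hand, $\psi_{I/Y}(f_*x)=(f_I)_*\pi^!x=h_*w$. $\Box$

Formula (3.1) only uses that $f$ is representable and separated.

**Lemma 3.4.** *Let $X$ be a $D$-stack whose geometric stabilizers are affine and contain no nontrivial torus. Then $X^\mu$ is of finite type, and $\psi:\mathbf G^D(X)\to\underline{\mathbf G}(X^\mu)$ is an equivalence.*

**Proof:** By localization and the five lemma, we may replace $X$ by the strata of a finite invariant stratification. We may also take $S$ affine. A noetherian stack with affine stabilizers is stratified by quotients of quasi-affine schemes by general linear groups [HR, Proposition 2.6]. Applying this to $[X/D]$, we may assume $X=[Y/GL_r]$, where $Y$ is quasi-affine with a commuting action of $D$.

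Let $\mathsf T\subset\mathsf B\subset GL_r$ be the diagonal and triangular subgroups, and consider
$$[Y/\mathsf T]\xrightarrow{\ a\ }[Y/\mathsf B]\xrightarrow{\ b\ }X .$$
The morphisms $a$ and $a^\mu$ are towers of torsors under vector bundles, so their inverse images are equivalences. The morphism $b$ is a flag bundle, so $b^*$ is injective. The morphism $b^\mu$ is a tower of nonempty disjoint unions of projective bundles, so $b^\mu_*$ is surjective. Assume the lemma for $[Y/\mathsf T]$. Lemma 3.2 then gives it for $[Y/\mathsf B]$, and gives injectivity for $X$. Lemma 3.3 gives surjectivity. Finite type follows from the surjectivity of $b^\mu a^\mu$.

So let $X=[Y/\mathsf T]$. Stratifying again, we may assume that $Y$ is affine, with coordinate ring generated by units homogeneous for $\mathsf T\times D$. Let $Q\subset\mathsf T\times D$ be the kernel of the action, and let $V$ be the spectrum of the ring of invariants. Then $Y\to V$ is a torsor under $(\mathsf T\times D)/Q$. The group $Q_0=Q\cap\mathsf T$ is finite by hypothesis.

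If $Q\to D$ is not surjective, a nonzero weight of $D$ is the weight of a unit on $X$, and both sides vanish. Otherwise $(\mathsf T\times D)/Q=\mathsf T/Q_0$ is a split torus, and the homogeneous units trivialize the torsor. Then
$$[X/D]=V\times BQ,\qquad X^\mu=\coprod_sV\times BQ_0,$$
where $s$ runs over the homomorphisms $\widehat Q\to\mathbf Q/\mathbf Z$ extending the inclusion of the character group $\widehat D$.

Inverse image identifies $\mathbf G(V)$ with $\underline{\mathbf G}(V\times BQ_0)$. Indeed, for the section $\sigma:V\to V\times BQ_0$, the map $\sigma_*\sigma^*$ is multiplication by a bundle of nonzero rank, hence is invertible on $\underline{\mathbf G}$. By linearity and Lemma 3.2 for $X\to V$, the map $\psi$ becomes the tensor product of $\mathbf G_*(V)$ with
$$\Lambda[\widehat Q]\otimes_{\Lambda[\widehat D]}\Lambda\longrightarrow\prod_s\Lambda,\qquad\xi\longmapsto(\mathbf e(s(\xi)))_s .$$
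This is bijective by Fourier inversion. $\Box$

**Proof of (1):** Fix a sector $\pi:I=Y^{\mu_m}\to Y$, and let $h:F\to I$ be its inverse image by $I_\mu f$. For $U\to I$ smooth with $U$ affine, we have $F_U=(X_U)^\mu$. The stack $X_U$ has finite stabilizers. By Lemma 3.4, $F=X_I^{D/I}$ for some $D=\mu_n$. By Lemma 1.1(4), the morphism $u:F\to X_I$ is finite. So $h$ is tame and proper.

By Theorem 2.7 and Lemma 2.6(1), it suffices to prove
$$(f_I)_*=h_*\circ\psi_{F/X_I}\quad\text{on }\mathbf G_*(X_I/I). \tag{3.2}$$
The map $\psi_{F/X_I}$ is the limit over $U$ of the equivalences of Lemma 3.4, so it is an equivalence. Put
$$\Phi=u_*\iota:\underline{\mathbf G}(F)\to\mathbf G(X_I/I).$$
By §2.2, $(f_I)_*\Phi=h_*$. Thus (3.2) will follow from $\psi_{F/X_I}\Phi=\mathrm{id}$.

The action on $F$ is trivial, so $F^{D/I}=F\sqcup J$ for some $J$, and $u^D$ is the identity on $F$. Lemma 3.3 gives
$$\psi_{F/X_I}\Phi=\psi_{F/F}\,\iota+(u^D|_J)_*\,\psi_{J/F}\,\iota .$$
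The first term is $can\circ\iota=\mathrm{id}$.

For the second, let $Z$ be an algebraic space proper over $F_U$, with trivial action. Then $Z\times_FJ\to J$ is representable and separated. Its fixed locus over $J$ is $Z\times_{F^D}J$, which is empty because $Z$ maps into the component $F$. By Lemma 2.2(1), $\mathbf G(Z\times_FJ/J)=0$. The operator of the sector $J\to F$ is functorial in $(U,Z)$. Hence $\psi_{J/F}\,\iota$ factors through
$$\lim_U\operatorname*{colim}_Z\mathbf G(Z\times_FJ/J)=0 .$$
This proves (1).

**Proof of (5):** We use a Hilbert scheme construction of the kind introduced by Artin [A, §6].

**Lemma 3.5.** *The stacks $H^D$, for $H\to X$ as in the definition of $\widehat{\mathbf G}(X)$, cover $X^D$.*

**Proof:** Let $U\to X$ be a smooth cover by an affine scheme. Take a geometric point $x$ of $X$ and a homomorphism $D\to\mathrm{Aut}(x)$, with image $\mu_r$. This group acts freely on the fibre $U_x$. An orbit is an invariant finite subscheme isomorphic to $\mu_r$, hence a local complete intersection.

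The relative Hilbert space $\mathrm{Hilb}^r(U/X)$ is representable and separated over $X$ [R]. It is smooth over $X$ on the locus of local complete intersections. Let $H$ be a quasi-compact open neighbourhood of the orbit in that locus. The orbit defines a point of $H^D$ above the given point of $X^D$.

The universal subscheme is closed in $U\times_XH$, so it is an algebraic space. It is finite and surjective over $H$. Therefore $H$ has finite stabilizers. $\Box$

Let $\pi:I=X^D\to X$. For any smooth separated representable $H\to X$, the inclusion $j:H^D\to H_I$ is a closed immersion of smooth $I$-stacks. Its normal bundle $N$ is moving. The maps
$$c_H=j^*\pi^!:\mathbf G(H)\longrightarrow\mathbf G(H^D/I)=\underline{\mathbf G}(H^D)$$
are functorial in $H$, and $c_X=\psi_{I/X}$. By (3.1) and the self-intersection formula, $c_H=\lambda_{-1}(N^\vee)\psi_{H^D/H}$.

If $H$ has finite stabilizers, assertion (4) shows that these maps give an equivalence $\mathbf G(H)\simeq\underline{\mathbf G}(I_\mu H)$ in the limit over $n$. Hence
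$$\widehat{\mathbf G}(X)\simeq\lim_n\lim_H\underline{\mathbf G}(H^{\mu_n}).$$
The index category of the $H$ has binary products, and $H\mapsto H^D$ preserves them. The colimit of the presheaves $H^D$ on the smooth site of $I$ is therefore the sieve they generate. This sieve is covering by Lemma 3.5, so the inner limit is $\underline{\mathbf G}(X^{\mu_n})$. This completes the proof of Theorem 3.1. $\Box$

### 3.2 The Grothendieck–Riemann–Roch formula

Now let $S=\operatorname{Spec}k$. Using motivic Borel–Moore homology [Kh2], put
$$H_i(X)=\prod_{d\in\mathbf Z}H^{BM}_{2d+i}(X,\Lambda(d)),\qquad H_i^{rep}(X)=H_i(I_\mu X).$$
For a quasi-projective scheme the factors are the higher Chow groups $CH_d(X,i)_\Lambda$.

Put $Ch^{rep}=Ch\circ\phi$. For a perfect complex $P$ on $X$, with weight components $P_a$ on $I_\mu X$, put
$$Td^{rep}(P)=Td(P_0)\prod_{a\ne0}\ \prod_{x\text{ Chern root of }P_a}\bigl(1-\mathbf e(-a)e^{-x}\bigr)^{-1}.$$
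Each factor is a constant raised to the rank of $P_a$, times the exponential of a universal linear combination of the $Ch_j(P_a)$. This defines it for any perfect complex.

Let $\theta$ be the isomorphism of Theorem 4.3, and define
$$\tau_X^{rep}=\theta_{I_\mu X}\circ\psi_X:\mathbf G_*(X)\longrightarrow H^{rep}_*(X).$$

**Theorem 3.6 (Grothendieck–Riemann–Roch).** *The following hold for all stacks over $k$, in all degrees.*

1. *For every tame proper $f:X\to Y$,*
$$\tau^{rep}_Y\circ f_*=(I_\mu f)_*\circ\tau^{rep}_X .$$
2. *One has $\tau_X^{rep}(yx)=Ch^{rep}(y)\,\tau_X^{rep}(x)$, and $\tau^{rep}$ commutes with localization sequences.*
3. *For every smooth $g:X\to Y$, with tangent complex $T_g$,*
$$\tau^{rep}_X(g^*y)=Td^{rep}(T_g)\cdot(I_\mu g)^*\tau_Y^{rep}(y).$$
*In particular, $\tau^{rep}_X(x)=Ch^{rep}(x)\,Td^{rep}(T_X)\cap[I_\mu X]$ if $X$ is smooth.*
4. *The map $\tau^{rep}_X$ factors through an isomorphism $\widehat{\mathbf G}_*(X)\simeq H^{rep}_*(X)$. It is itself bijective if the geometric stabilizers are affine and contain no nontrivial torus.*

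**Proof:** Compose Theorems 3.1 and 4.3. For (3), apply Lemma 4.4 to the finitely many weight components of $L_g$ on each $X^{\mu_n}$. It shows that the identity can be checked after smooth base changes on which Theorem 3.1(3) applies. $\Box$

**Corollary 3.7.** *Let $f:X\to Y$ be a proper morphism of smooth stacks with affine diagonal. If $\operatorname{char}k>0$, assume that $f$ has finite cohomological dimension. Then for all $x\in\mathbf G_*(X)$,*
$$(I_\mu f)_*\bigl(Ch^{rep}(x)\,Td^{rep}(T_X)\bigr)=Ch^{rep}(f_*x)\,Td^{rep}(T_Y).$$

**Proof:** The diagonal of $f$ is proper and affine, hence finite. This makes $f$ tame in characteristic zero. In characteristic $p$, let $H$ be a geometric relative stabilizer. The morphism $BH\to X$ and the corresponding point of $Y$ are affine morphisms, so $H$ has finite cohomological dimension. Its group algebra is self-injective, hence semisimple. So $f$ is again tame. $\Box$

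**Remark:** If $k$ has characteristic zero and contains the roots of unity, $I_\mu X$ is the stack of finite-order automorphisms used in [T2]. The corollary is then the formula asked for there, with the conormal bundle of $I_\mu X\to X$ understood as a complex. In characteristic $p$, the components of order divisible by $p$ are needed as well, as $B\mu_p\to\operatorname{Spec}k$ shows.

### 3.3 Examples and counterexamples

If $X$ is tame and proper over $k$, Theorem 3.6 gives $\chi(X,\mathcal F)=\int_{I_\mu X}\tau^{rep}_X(\mathcal F)$ for every coherent sheaf $\mathcal F$.

Let $G$ be a connected complex reductive group, and let $s$ be an element of finite order whose centralizer is a maximal torus. The constant term of $Td^{rep}(T_{BG})$ at $s$ is the Weyl density $\prod_\alpha(1-\alpha(s))$. Corollary 3.7, applied to the inclusion of a Borel subgroup, gives the Weyl character formula.

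Tameness cannot be dropped from Theorem 3.6, even by redefining $f_*$. In characteristic $p$, the proper morphism $f:B(\alpha_p\rtimes\mu_p)\to B\mu_p$ has a finite section $\sigma$. Both groups $\mathbf G_0$ equal $\Lambda[z]/(z^p-1)$, and $\sigma_*$ is multiplication by $1+z+\dots+z^{p-1}$. This is not injective, so no map $f_*$ satisfies $f_*\sigma_*=\mathrm{id}$.

The completion in (4) cannot be dropped either, even if one asks only for injectivity.

**Proposition 3.8.** *Over any infinite field there is a stack $X$ with affine diagonal, all of whose geometric stabilizers are $\mathbf G_m^2$, such that $\tau_X^{rep}$ is not injective on $\mathbf G_0(X)$.*

**Proof:** Let $\Gamma\subset SL_2(\mathbf Z)$ be generated by
$$u(a,b)=(a+3b,\,b),\qquad v(a,b)=(a,\,b+3a).$$
Put $m_1=(1,0)$ and $m_2=(10,9)$.

These vectors lie in different $\Gamma$-orbits. Indeed, $u$ fixes $m_1$. A nonzero power of $v$ maps the region $|a|>2|b|$ into the region $|b|>2|a|$, and a nonzero power of $u$ does the reverse. So the orbit of $m_1$ stays in these two regions, and $m_2$ lies in neither.

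They do lie in the same orbit modulo every $n$. The exponents of $u$ and $v$ can be prescribed independently at different primes, so it suffices to take $n=\ell^r$ with $\ell$ prime. For $\ell\ne3$, the image of $\Gamma$ is $SL_2(\mathbf Z/n)$, which is transitive on unimodular vectors. For $\ell=3$, the number $10$ is invertible, and powers of $v,u,v$ give
$$(10,9)\mapsto(10,3)\mapsto(1,3)\mapsto(1,0).$$

Let $C$ be obtained from $\mathbf P^1$ by identifying two pairs of rational points. Gluing the lattice $\mathbf Z^2$ by $u$ and $v$ at the two nodes gives the character sheaf of a torus $\mathcal T$ over $C$, as in [SGA3, X]. Let $X=B\mathcal T$. Choose a smooth rational point $c\in C$. For $m\in\mathbf Z^2$, let $\delta_m\in\mathbf G_0(X)$ be the class of the character $m$ on the fibre $X_c=B\mathbf G_m^2$.

All rational points of $\mathbf P^1$ have the same class. Moving $c$ to the two branches of each node shows that $\delta_m$ depends only on the orbit $\Gamma m$.

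Coherent sheaves on $X$ are coherent sheaves with quasi-compact support on the character scheme of $\mathcal T$. That scheme is a union of proper rational curves indexed by $\mathbf Z^2$, and its connected components correspond to the $\Gamma$-orbits. The Euler characteristic on the component of $m_1$ is $1$ on $\delta_{m_1}$ and $0$ on $\delta_{m_2}$. Hence $\delta_{m_1}\ne\delta_{m_2}$.

By Theorem 3.6, the restriction of $\tau^{rep}(\delta_m)$ to $X^{\mu_n}$ is the direct image of
$$\Bigl(\mathbf e(s(m))\,e^{c_1(m)}\cap[B\mathbf G_m^2]\Bigr)_{s\in\mathrm{Hom}(\mathbf Z^2,\frac1n\mathbf Z/\mathbf Z)} .$$
On a fixed residue class modulo $n$, each homogeneous component of this restriction is a polynomial function of $m$. It is invariant under $u^n$ and $v^n$, which generate a Zariski dense subgroup of $SL_2$. It is therefore constant.

So the restriction depends only on the orbit of $m$ modulo $n$. As this holds for all $n$, we get $\tau^{rep}(\delta_{m_1})=\tau^{rep}(\delta_{m_2})$. $\Box$

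### 3.4 Conclusion

Over a field, the Riemann–Roch formula with coefficients in the representations holds for all stacks and all tame proper morphisms. Over a general base we have proved it only in the Lefschetz form, because the comparison in §4.2 uses a Künneth formula that needs a field. We have not tried to characterize $\tau^{rep}$ by its properties.

## 4. Appendix

### 4.1 $G$-theory as a motivic sheaf

Let $\mathbf D(X)$ be the $\infty$-category of modules over $KGL\otimes\Lambda$ in motivic spectra. On schemes it has the six operations, localization, étale descent and invariance under universal homeomorphisms [CD, §§13–14]. It extends to stacks by smooth descent, with $f_!$ and $f^!$ for all morphisms ([LZ], [Kh2, Appendix A]). For smooth $g$, an orientation and Bott periodicity give $g^!\simeq g^*$.

The objects of $\mathbf D(X)$ are the homotopy invariant, Bott periodic sheaves of $\mathbf K$-modules on smooth $X$-schemes [Ho]. So $U\mapsto\mathbf G(U)$ is an object $\mathcal G_X$, as in [J]. Its spectrum of global sections is $\underline{\mathbf G}(X)$, and $g^*\mathcal G_Y=\mathcal G_X$ for smooth $g:X\to Y$. For proper representable $f:X\to Y$, the direct image $f_*\mathcal G_X\to\mathcal G_Y$ has an adjoint
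$$\chi_f:\mathcal G_X\to f^!\mathcal G_Y .$$

**Lemma 4.1.** *The maps $\chi_f$ extend to all separated representable morphisms. Up to homotopy, they are compatible with composition, smooth base change and exterior products. They are isomorphisms.*

**Proof:** A compactification $f=\bar f\circ j$, with $j$ open and $\bar f$ proper and representable, gives the map $j^*\chi_{\bar f}$. This is functorial for smooth base change on $Y$, and for morphisms of compactifications which are cartesian over $X$.

In general, take a smooth cover $U\to Y$ with semi-simplicial nerve $U_\bullet$, and a compatible system of compactifications of the $X_{U_p}\to U_p$. Such systems exist. For $U$ affine, compactify $X_U$ by Nagata's theorem [CLO]. Over $U_p$, take the closure of $X_{U_p}$ in the product of the $p+1$ inverse images of this compactification. Descent then defines $\chi_f$.

Any two systems are dominated by a third, obtained by taking closures in products. So the homotopy class of $\chi_f$ is well defined. For a composite $X\to Y\to Y'$, compactify $Y$ over a cover of $Y'$, and then compactify $X$ over that compactification. The three compatibilities thus reduce to the proper case.

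For an immersion, $\chi_f$ is invertible by localization. Let $p:\mathbf A^1_Y\to Y$ be the projection and $s$ its zero section. The source and target of $\chi_p$ lie in the image of the fully faithful functor $p^!$, on which $s^!$ is conservative. Since $s^!\chi_p\circ\chi_s=\mathrm{id}$, the map $\chi_p$ is invertible. This covers all morphisms of affine schemes. In general, localize on $Y$ and stratify $X$ by affine schemes. The exceptional restrictions to the strata are jointly conservative. $\Box$

**Lemma 4.2.** *Let $h:F\to U$ be proper with finite diagonal, with $U$ affine. Then $h_!\simeq h_*$. Moreover $\operatorname{colim}q_*q^!\simeq\mathrm{id}$, where $q:Z\to F$ runs over the proper morphisms from algebraic spaces.*

**Proof:** There is a finite surjection $q_0:Z_0\to F$ from a scheme [EHKV, Theorem 2.7]. Stratify $F$ so that $q_0$ is flat with a constant number of geometric points over each stratum. There it is a universal homeomorphism followed by a finite étale cover, so $\mathrm{id}\to q_{0*}q_0^*$ splits. By localization, every object of $\mathbf D(F)$ is a finite extension of retracts of objects in the image of $q_{0*}$.

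The natural map $h_!\to h_*$ is invertible on that image, hence everywhere. It also follows that $q_0^!$ is conservative. This functor preserves colimits, so we may apply it before proving the second assertion. By base change we obtain the analogous colimit over the spaces $Z\times_FZ_0\to Z_0$. The functor $Z\mapsto Z\times_FZ_0$ is a right adjoint, hence cofinal in the category of spaces proper over $Z_0$. That category has the final object $Z_0$. $\Box$

**Proof of Proposition 2.3:** The functor $\Gamma(F,-)=\Gamma(U,h_!-)$ preserves colimits. Apply it to $\operatorname{colim}q_*\mathcal G_Z\simeq\mathcal G_F$, which follows from Lemmas 4.1 and 4.2. $\Box$

The same colimit defines $h_*\mathcal G_F\to\mathcal G_U$, functorially in $U$. By descent we obtain $\chi_h$ for every proper $h$ with finite diagonal. It induces the direct image of §2.2, and it is invertible because $q_0^!\chi_h$ is.

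These maps are compatible with composition, smooth base change and exterior products. Indeed, on the terms $q_*\mathcal G_Z$ of the colimit, these are the functorial identities for proper representable morphisms.

Consider a cartesian square formed from such an $h$ and a separated representable $f$. The two composites of the maps $\chi$ around it agree. To see this, pull back a system of compactifications of $f$ along $h$, and use compatibility with composition for proper morphisms.

### 4.2 Comparison with motivic homology

Let $S=\operatorname{Spec}k$, and let $\omega_X\in\mathbf D(X)$ be the exceptional inverse image of the unit. We use three results on rational motives.

* The Chern character is a ring isomorphism $KGL_{\mathbf Q}\simeq\bigoplus_d\mathbf Q(d)[2d]$ [CD, §14.2].
* Duality holds: $\underline{\mathrm{Hom}}(\omega_X,\omega_X)\simeq\mathbf 1$ [CD, §15.2].
* The Künneth formula holds: $f^!A\boxtimes g^!B\simeq(f\times g)^!(A\boxtimes B)$ [JY, §2].

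They pass to $\mathbf D$ by extension of scalars, and to stacks by descent.

On a scheme, only finitely many $d$ contribute to each homotopy group, so the sum above is also a product. Hence $\pi_i\Gamma(X,\omega_X)=H_i(X)$. Direct images in $H_*$ come from $h_*=h_!$. Smooth inverse images and Chern classes use the usual orientation of motivic cohomology. We write $H^0(X)=\pi_0\Gamma(X,\mathbf 1)$.

**Theorem 4.3.** *There are isomorphisms $\theta_X:\underline{\mathbf G}_*(X)\simeq H_*(X)$, with $\theta_{\operatorname{Spec}k}(1)=1$. They commute with localization sequences and with direct images by proper morphisms with finite diagonal. They satisfy $\theta(yx)=Ch(y)\theta(x)$, and $\theta_Xg^*=Td(T_g)\,g^*\theta_Y$ for every smooth $g:X\to Y$.*

We first prove a splitting principle for complexes.

**Lemma 4.4.** *Let $P$ be a perfect complex of amplitude $[0,1]$ on a stack $T$. There are smooth morphisms $T_b\to T$, jointly injective on $H_*$, on which $P$ is a two-term complex of vector bundles.*

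**Proof:** The morphisms $\mathcal O^b\to P[1]$ form a vector bundle stack over $T$, which has the same homology as $T$. Let $T_b$ be the open substack where $\mathcal O^b\to H^1(P)$ is surjective. There the fibre of $\mathcal O^b\to P[1]$ is a vector bundle $N^\vee$, and $P=[N^\vee\to\mathcal O^b]$.

The codimension of the complement of $T_b$ tends to infinity with $b$. The groups $H^{BM}_*(-,\Lambda(d))$ vanish on stacks of dimension less than $d$. By localization, inverse image is injective on each factor of $H_*(T)$ once $b$ is large. $\Box$

**Proof of Theorem 4.3:** We adapt Van den Bergh's notion of a rigid dualizing complex [VdB].

*Construction.* By Lemma 4.1, $\mathcal G_X$ is locally isomorphic to $\omega_X$. By duality, $\mathcal G_X=L\otimes\omega_X$ with $L$ invertible. The map $\mathcal G_X\boxtimes\mathcal G_Y\to\mathcal G_{X\times Y}$ is an isomorphism, since locally it is the Künneth isomorphism.

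Call an isomorphism $\theta:\mathcal G_X\to\omega_X$ *rigid* if it is homotopic to the composite
$$\mathcal G_X\xrightarrow{\ \chi_\Delta\ }\Delta^!(\mathcal G_X\boxtimes\mathcal G_X)\xrightarrow{\ \Delta^!(\theta\boxtimes\theta)\ }\Delta^!(\omega_X\boxtimes\omega_X)=\omega_X .$$
The isomorphism $\chi_\Delta$ gives $L\simeq L^{\otimes2}$, so $L$ is trivial. Homotopy classes of isomorphisms $\theta$ therefore form a torsor under $H^0(X)^\times$. Multiplying $\theta$ by a unit $w$ multiplies the composite by $w^2$. Hence exactly one class $\theta_X$ is rigid. It is linear for the Chern character, being a morphism of $KGL$-modules. By uniqueness, $\theta_{X\times Y}=\theta_X\boxtimes\theta_Y$.

*Direct images.* Let $f:X\to Y$ be separated and representable, or proper with finite diagonal. The two composites of the maps $\chi$ attached to $\Delta_Y\circ f=(f\times f)\circ\Delta_X$ agree. In the first case this is Lemma 4.1. In the second, factor $\Delta_X$ through the finite morphism $X\to X\times_YX$, and apply the last paragraph of §4.1 to $f\times f$ and $\Delta_Y$.

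It follows that $f^!\theta_Y\circ\chi_f$ is rigid, so
$$\theta_X=f^!\theta_Y\circ\chi_f . \tag{4.1}$$
This gives the compatibility with direct images and localization.

*Inverse images.* For smooth $g$, define $t(g)\in H^0(X)^\times$ by $\theta_X=t(g)\,g^*\theta_Y$. This unit is multiplicative under composition. It commutes with separated representable base change by (4.1) and Lemma 4.1. It commutes with base change along a projection $Y'\times Y\to Y$ by the product formula. Factoring a morphism through its graph shows that it commutes with every base change.

Deform the diagonal $X\to X\times_YX$ to its normal cone. The deformation is smooth over $X\times\mathbf A^1$ and has a section. By homotopy invariance, $t(g)$ equals the corresponding unit for the vector bundle stack of $T_g$, restricted to the vertex. Write it as $t(T_g)$.

If $T_g=[E\to N]$, multiplicativity for $N\to[N/E]\to X$ gives $t(N)=t(E)\,t(T_g)$. In particular, $t$ is a multiplicative characteristic class of vector bundles. It is given by an invertible series $Q\in H^0(B\mathbf G_m)=\Lambda[[x]]$.

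Compatibility with direct images and $\chi(\mathbf P^1,\mathcal O(m))=m+1$ give $Q(0)=1$. Then $\chi(\mathbf P^r,\mathcal O)=1$ says that the coefficient of $x^r$ in $Q^{r+1}$ is $1$ for every $r$. This characterizes $Q=x/(1-e^{-x})$. The formula for $g^*$ thus holds after any smooth base change on which $T_g$ is a complex of bundles. By Lemma 4.4 it holds in general. $\Box$
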